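\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\St}{\mathrm{St}}
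\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Eisenstein congruences for odd orthogonal groups and the parity of Artin $L$-functions at $s=1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\tau$ be an irreducible symplectic Artin representation of a totally complex number field. We show that the order of vanishing of $L(s,\tau)$ at $s=1/2$ has the same parity as a multiplicity in a ray class group modulo $p$. The multiplicity is that of $\tau$ twisted by a suitable square root of the cyclotomic character, and $p$ is any large prime for which such a square root exists. For totally complex fields, this answers the parity form of the question whether Artin $L$-functions satisfy an analogue of the Birch and Swinnerton-Dyer conjecture at their central point.

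The proof lifts the twisted representation, induced to $\Q$ and reduced modulo $p$, to a potentially automorphic representation. We then raise the level until two Selmer groups vanish. If the parities disagreed, an Eisenstein congruence on a definite orthogonal group would contradict Arthur's multiplicity formula.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $L/K$ be a finite Galois extension of number fields and let $\tau$ be an irreducible self-dual complex representation of $\Gal(L/K)$. The functional equation of the Artin $L$-function gives
\[(-1)^{\ord_{s=1/2}L(s,\tau)}=W(\tau),\]
where $W(\tau)$ is the root number. This sign is $+1$ when $\tau$ is orthogonal, by a theorem of Fr\"ohlich and Queyrut. It can be $-1$ when $\tau$ is symplectic, and this is how Armitage \cite{Arm} found a Dedekind zeta function vanishing at $1/2$.

It is an old problem to say what such a zero measures. At integers, the orders of vanishing of $L(s,\tau)$ are multiplicities in groups of units and higher $K$-groups. The point $1/2$ calls instead for a square root of the Tate motive \cite{Man}. Over a function field a supersingular elliptic curve plays this role \cite{Rmc}, but over a number field there is no such motive. Deninger \cite{Den} has recently asked whether there are nevertheless natural vector spaces whose dimensions are the orders of vanishing at $1/2$, as in the conjecture of Birch and Swinnerton-Dyer. This paper concerns the parity form of the question: is the order of vanishing congruent modulo $2$ to the dimension of a Selmer group? We show that it is when $K$ is totally complex.

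Fix an odd prime $p$ and an isomorphism $\overline\Q_p\cong\C$. A \emph{half twist} is a continuous character $\xi:G_K\to\overline\Z_p^\times$ whose square is the cyclotomic character. At a finite place $v\nmid p$ it has the form $\xi_v=\eta_v|\cdot|_v^{1/2}$ with $\eta_v^2=1$. We say $\xi$ is \emph{adapted to $L$} if
\begin{itemize}
\item $\eta_v=1$ at the places ramified in $L/K$;
\item for some prime $\ell\ne p$ which splits completely in $K$ and is unramified in $L$, the character $\xi$ is ramified at exactly one place above $\ell$.
\end{itemize}
Both conditions can be arranged by multiplying $\xi$ by a quadratic character. If $K$ is totally complex, half twists exist for a set of primes $p$ of positive density (Lemma \ref{lemhalf}).

Let $L_\xi$ be the extension of $L$ cut out by the reduction $\bar\xi$, let $\mathfrak m$ be the product of the squares of the primes of $L_\xi$ above $p$, and put
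\[m(\tau,\xi)=\text{multiplicity of $\bar\tau\otimes\bar\xi$ in }\Cl_{\mathfrak m}(L_\xi)\otimes\overline{\mathbb F}_p .\]
Our main result is the following; it is Theorem \ref{thmmain} below.

\begin{introthm}\label{thmA}
Assume:
\begin{itemize}
\item $K$ is totally complex and $\tau$ is irreducible and symplectic;
\item $p$ exceeds a constant depending only on $[K:\Q]\dim\tau$;
\item $p$ is unramified in $L$ and does not divide $[L:K]$;
\item $\xi$ is a half twist adapted to $L$.
\end{itemize}
Then
\[m(\tau,\xi)\equiv\ord_{s=1/2}L(s,\tau)\pmod 2.\]
In particular, if $W(\tau)=-1$, then $\bar\tau\otimes\bar\xi$ occurs in $\Cl_{\mathfrak m}(L_\xi)\otimes\overline{\mathbb F}_p$ for every such $p$ and $\xi$.
\end{introthm}

The theorem does not determine the order of vanishing itself. It also says nothing about fields with a real place, over which half twists do not exist.

Symplectic root numbers govern the additive Galois module structure of rings of integers, by work of Fr\"ohlich \cite{Fro} and M.~J.~Taylor \cite{Tay}. Chinburg \cite{Chi} conjectured that they govern the multiplicative structure too. Combining Theorem \ref{thmA} with Taylor's theorem gives an unconditional link between the two sides.

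\begin{introcor}
Let $L/K$ be a tame extension of a totally complex field with quaternion group $Q_8$, let $\tau$ be its two-dimensional irreducible representation, and let $p,\xi$ be as in Theorem \ref{thmA}. Then the ring of integers of $L$ is free over $\Z[Q_8]$ if and only if $m(\tau,\xi)$ is even.
\end{introcor}

We now explain the proof and where its ingredients come from. Ribet \cite{Rib} constructed Galois extension classes from congruences between Eisenstein series and cusp forms, and Mazur and Wiles \cite{MW} made this quantitative using Fitting ideals. Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC} replaced the Eisenstein series by a nontempered cusp form which exists when a root number is $-1$. None of this applies directly to $\tau\otimes\xi$, which has Sen weights $1/2$ and lives over an arbitrary totally complex field. Moreover, the method gives the nonvanishing of a Selmer group and not its parity.

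The first difficulty disappears after induction to $\Q$ and reduction modulo $p$. A symplectic representation with cyclotomic multiplier is automatically odd, so it has geometric lifts of regular weight \cite{FKP}, and these are potentially automorphic \cite{BLGGT}. Section \ref{secback} recalls these results, together with those of Mazur--Rubin and Nekov\'a\v r which carry parity statements across congruences.

Sections \ref{secgroup} and \ref{seceis} prove the following, for the automorphic representations which we call good (Definition \ref{defgood}).

\begin{introthm}\label{thmC}
Let $\rho$ be a good representation of the Galois group of a totally real field $F$. If $H^1_f(F,\rho)=H^1_f(F,\rho(-1))=0$, then the root number of $\rho$ is $+1$.
\end{introthm}

The arguments of \cite{SU,BC} use the finiteness of the unit group of the base field, which fails here. We argue differently. If the sign is $-1$, there is a form on a definite orthogonal group with Galois representation $\rho\oplus1\oplus\chi$, where $\chi$ is cyclotomic. The vanishing of the Selmer groups forces suitable forms congruent to it to be endoscopic. But the local signs which allow the nontempered form to exist forbid tempered endoscopic forms.

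Section \ref{seclevel} passes from nonvanishing to parity. Given a good $\rho$ with large image, we find a congruent good representation for which both groups in Theorem \ref{thmC} vanish. This uses auxiliary primes in the manner of Ramakrishna \cite{Rmk}. Lowering Selmer ranks by raising the level is due, for $GL_2$, to Bertolini--Darmon and W.~Zhang \cite{Zha}. Section \ref{secartin} descends to $\Q$ by Solomon's induction theorem, as is done for elliptic curves in \cite{Nek09}, and computes the local terms.

Finally, we mention related work. Burungale--Kobayashi--Nakamura--Ota \cite{BKNO} study parity in symplectic families of rank two, and Garai--Jha--Shekhar \cite{GJS} compare parities for congruent Panchishkin representations. I know of no earlier result relating $W(\tau)$ to the parity of a class group rank. We use Arthur's classification \cite{Art} as published; the results on which that book was conditional are supplied in the preprints \cite{AGIKMS,HD}.

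\section*{Notation and conventions}

\subsubsection*{Galois theory}
The coefficient field $E$ is a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. The cyclotomic character is $\chi$, its reduction is $\omega$, and its Hodge--Tate weight is $1$. We write $G_v$ for a decomposition group and $\Fr$ for an arithmetic Frobenius element. Class field theory is normalized so that $\chi=|\cdot|_v$ for $v\nmid p$.

A \emph{symplectic} representation of a local or global Galois group is a continuous, finitely ramified homomorphism to $GSp_{2g}(\cO)$ with multiplier $\chi$, or to $GSp_{2g}(k)$ with multiplier $\omega$. (For the Artin representation $\tau$ the multiplier is trivial.) At $v\nmid p$, \emph{pure} means that the Weil--Deligne representation is pure of weight $-1$.

\subsubsection*{Root numbers}
For a symplectic representation $\rho_v$ of $G_v$ with $v\nmid p$, let $\epsilon(\rho_v)=\pm1$ be the root number of its Weil--Deligne representation. If $F$ is totally real and $\rho$ is a symplectic representation of $G_F$ which is crystalline above $p$, let $h(\rho)$ be the sum of its positive Hodge--Tate weights over all embeddings $F\to\overline\Q_p$. Put
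\[\epsilon(\rho)=(-1)^{h(\rho)}\prod_{v\nmid p\infty}\epsilon(\rho_v),\qquad \delta(\rho)=(-1)^{\dim H^1_f(F,\rho)}\,\epsilon(\rho),\]
where $H^1_f$ is the Bloch--Kato Selmer group with coefficients in $E$.

\subsubsection*{Automorphic representations}
We call $\rho$ \emph{automorphic} if it corresponds at almost all places to $\pi\otimes|\det|^{1/2}$, for a self-dual regular algebraic cuspidal representation $\pi$ of $GL_{2g}(\A_F)$. Then $\pi$ is tempered and the correspondence holds at all finite places \cite{Car}. Hence $\rho$ is pure at all $v\nmid p$. If $\rho$ is crystalline above $p$, then $\pi$ is unramified there and $\epsilon(\rho)=\epsilon(1/2,\pi)$. The symbols $\times$ and $\rtimes$ denote normalized parabolic induction.

\section{Congruences and automorphy}\label{secback}

This section collects the results on Galois representations that we take from the literature. Section \ref{subparity} concerns parity and Section \ref{sublift} concerns lifts.

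\subsection{Parity under congruences}\label{subparity}

Let $\rho$ be symplectic. Local duality makes $H^1(G_v,\rho\otimes E)$ and $H^1(G_v,\bar\rho)$ into quadratic spaces. A Lagrangian in the former \emph{propagates} to one in the latter: take its preimage in $H^1(G_v,\rho)$ and reduce. Let $\cL(\rho_v)$ be the propagation of $H^1_f$.

\begin{proposition}\label{propparity}
Assume $H^0(F,\bar\rho)=0$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(Flach \cite{Fla})} The Selmer group of $\rho\otimes E$ for Lagrangian local conditions, and that of $\bar\rho$ for their propagations, have dimensions of the same parity.
\item \textup{(Mazur--Rubin \cite[Theorem 1.4]{MR})} For two systems $\cL,\cL'$ of Lagrangian local conditions on $\bar\rho$, almost all unramified,
\[\dim\Sel_{\cL}-\dim\Sel_{\cL'}\equiv\sum_v\dim\cL_v/(\cL_v\cap\cL'_v)\pmod2.\]
\item \textup{(Nekov\'a\v r \cite[Theorem 2.17]{Nek15})} If $v\nmid p$ and $\rho_v,\rho_v'$ are pure symplectic lifts of $\bar\rho|_{G_v}$, then $\epsilon(\rho_v)=\epsilon(\rho'_v)$ if and only if $\cL(\rho_v)\cap\cL(\rho'_v)$ has even codimension in $\cL(\rho_v)$.
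\end{enumerate}
\end{proposition}

Suppose $\rho$ is pure away from $p$ and crystalline above $p$. For each $v\nmid p$ let $\rho'_v$ be a pure symplectic lift of $\bar\rho|_{G_v}$, unramified for almost all $v$. Let $\cL'$ be given by $\cL(\rho'_v)$ for $v\nmid p$ and by $\cL(\rho_v)$ for $v\mid p$. The three statements together give
\begin{equation}\label{eqdelta}
\delta(\rho)=(-1)^{\dim\Sel_{\cL'}+h(\rho)}\prod_{v\nmid p\infty}\epsilon(\rho'_v).
\end{equation}

At $p$ we use \emph{Liu's theorem} \cite{Liu}: a lattice is crystalline if its reductions modulo all powers of $\varpi$ are subquotients of crystalline representations with weights in a fixed interval.

\begin{lemma}\label{lemcont}
Let $v\mid p$ and let $\rho_v$ be symplectic and crystalline. If $\rho_v'$ is symplectic over $\cO$, crystalline with the same weights, and sufficiently close to $\rho_v$, then $\cL(\rho'_v)=\cL(\rho_v)$.
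\end{lemma}

\begin{proof}
Let $\rho_j\to\rho_v$ be such representations, and suppose $\bar c\in\cL(\rho_j)$ for infinitely many $j$. Lift $\bar c$ to integral crystalline cocycles $c_j$ for $\rho_j$. As $G_v$ is topologically finitely generated, a subsequence converges to a cocycle for $\rho_v$, which is crystalline by Liu's theorem. So $\bar c\in\cL(\rho_v)$. Since $H^1(G_v,\bar\rho)$ is finite, $\cL(\rho_j)\subset\cL(\rho_v)$ for large $j$, and both are Lagrangian.
\end{proof}

\subsection{Lifts and potential automorphy}\label{sublift}

From now on $g\ge2$, and $p>4g+2$ is large enough in terms of $g$ for the next theorem to hold. Symplectic representations are always odd, so we omit that hypothesis.

\begin{theorem}[{\cite[Theorem A]{FKP}}]\label{thmfkp}
Let $\bar\rho:G_\Q\to GSp_{2g}(k)$ be symplectic and absolutely irreducible on $G_{\Q(\zeta_p)}$. Let $S$ be a finite set of primes containing $p$ and the ramified primes. For $\ell\in S$ let $\rho_\ell$ be a symplectic lift of $\bar\rho|_{G_\ell}$, with $\rho_p$ crystalline of distinct weights. After enlarging $\cO$ in a way depending only on the $\rho_\ell$, there is for every $m$ a symplectic lift $\rho$ of $\bar\rho$ such that:
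\begin{itemize}
\item its image contains $\ker(Sp_{2g}(\cO)\to Sp_{2g}(k))$;
\item for $\ell\in S$, a conjugate of $\rho|_{G_\ell}$ by this kernel is congruent to $\rho_\ell$ modulo $\varpi^m$;
\item $\rho|_{G_p}$ lies on the same component of the crystalline lifting ring as $\rho_p$.
\end{itemize}
\end{theorem}

We use the notion of potential diagonalizability from \cite[\S1.4]{BLGGT}. It depends only on the component of the crystalline lifting ring, and it holds for crystalline representations which become sums of characters over a finite extension.

\begin{theorem}[{\cite[Theorems 4.2.1, 4.5.1, Lemma 2.2.2]{BLGGT}}]\label{thmblggt}
Let $F$ be totally real. Let $\rho$ be a symplectic representation of $G_F$, potentially diagonalizable of regular weight above $p$, with $\bar\rho|_{G_{F(\zeta_p)}}$ absolutely irreducible.
\begin{enumerate}[label=(\alph*)]
\item If another such representation with the same reduction is automorphic, so is $\rho$.
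\item $\rho$ becomes automorphic over a totally real Galois extension $F'/F$, which may be taken linearly disjoint from any given finite extension. If $\rho$ stays irreducible over $F'$, it is then automorphic over every intermediate field over which $F'$ is solvable.
\end{enumerate}
\end{theorem}

A symplectic representation of $G_v$, $v\nmid p$, will be called \emph{discrete} if it is an orthogonal sum of pairwise nonisomorphic absolutely irreducible representations over $\overline\Q_p$. Such a representation has no inertia invariants. Its adjoint $H^1$ vanishes, so nearby symplectic representations are conjugate to it.

\begin{definition}\label{defgood}
Let $F$ be totally real. A symplectic representation $\rho$ of $G_F$ is \emph{good} if it is automorphic and:
\begin{enumerate}[label=(\arabic*)]
\item $[F(\zeta_p):F]=p-1$ and $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
\item above $p$ it is crystalline and potentially diagonalizable, and no Hodge--Tate weight is $0$ or $1$;
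\item it is discrete at two places $v_0,v_1$;
\item some $\gamma_0\in G_F$ has $\chi(\gamma_0)=1$ and $\det(1-\rho(\gamma_0))\ne0$.
\end{enumerate}
\end{definition}

For good $\rho$ and $v\nmid p$, purity shows that $H^1(G_v,\cdot)=H^1_f(G_v,\cdot)$ for $\rho$, for $\rho(-1)$ and for the adjoint representation.

Cuspidal representations are not known in general to have irreducible Galois representations. The next lemma is our substitute.

\begin{lemma}\label{lemsummand}
Let $\pi'$ and $\pi''$ be self-dual regular algebraic cuspidal representations of $GL_{2g}(\A_F)$ and $GL_{2g+2}(\A_F)$. Then the Galois representation of $\pi''$ is not the sum of that of $\pi'$ and a representation with Hodge--Tate weights $\{0,1\}$.
\end{lemma}

\begin{proof}
Suppose it is. By \cite[Theorem D]{PT} there is a prime $\ell$ for which an $\ell$-adic representation $r''$ of $\pi''$ is irreducible. Let $r'$ be the corresponding representation for $\pi'$, and let $\mathbf G$ be the Zariski closure of the image of $r'\oplus r''$. The Satake parameters of $\pi'$ are among those of $\pi''$. Hence the characteristic polynomial of $r'$ divides that of $r''$ on all of $\mathbf G$, and each weight of $r'$ for a maximal torus is a weight of $r''$.

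A Hodge--Tate cocharacter takes distinct values on the $2g+2$ weights of $r''$. Since Hodge--Tate weights are read from the infinitesimal character, its largest value is also attained on $r'$. So $r'$ contains an extremal weight of one irreducible constituent of $r''|_{\mathbf G^\circ}$. These constituents are permuted transitively by the normalizer of the torus. The set of weights of $r'$ is saturated and stable under this normalizer, so it contains all $2g+2$ weights of $r''$. This is absurd.
\end{proof}

\section{The group $SO_{2g+3}$}\label{secgroup}

In Section \ref{subwhit} we find a local operator which preserves integrality and controls the signs of tempered representations. In Section \ref{subcap} we construct the nontempered form used in the congruence.

\subsection{Degenerate Whittaker models}\label{subwhit}

Here $G$ is the split group $SO_{2g+3}$ over a nonarchimedean field of characteristic zero. Let $P$ be the stabilizer of an isotropic line, with Levi $GL_1\times G_0$, where $G_0=SO_{2g+1}$. Let $N^+$ be its radical, on which $t\in GL_1$ acts by multiplication by $t$, and let $N^-$ be the opposite radical. Fix a maximal unipotent subgroup $U_0\subset G_0$ and a generic character $\vartheta$ of it. Extend $\vartheta$ trivially to $U=U_0N^+$, and put $D(\Pi)=\Pi_{U,\vartheta}$.

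\begin{lemma}\label{lemwhit}
If $\Pi$ is irreducible, tempered and not generic, then $D(\Pi)=0$.
\end{lemma}

\begin{proof}
We use the exchange of roots of \cite[Lemma 2.2]{GRS}. Each $N^\pm$ is the standard representation of $G_0$. Let $N_a^\pm$ be its $U_0$-stable subspace of dimension $a$. The $a$th weight of the standard representation has height $g+1-a$. So $U(a,b)=U_0N_a^+N_b^-$ is a unipotent group for $a+b\le2g+1$, and $\vartheta$ extends trivially to it for $a+b\le2g$.

Let $a+b=2g$ and $b\ge1$. The last root of $N^+_{a+1}$ and the last root of $N_b^-$ add up to a simple root of $G_0$. Their root groups therefore act on $\Pi_{U(a,b-1),\vartheta}$ through a Heisenberg group with nontrivial central character. By the Stone--von Neumann theorem,
\[\Pi_{U(a+1,b-1),\vartheta}\cong\Pi_{U(a,b),\vartheta}\otimes|t|^{\pm1}\]
as representations of $GL_1$. Hence $\Pi_{U(2g,0),\vartheta}\cong\Pi_{U(0,2g),\vartheta}\otimes|t|^c$ with $|c|\le2g$.

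Since $\Pi$ is not generic, the remaining root group of $N^+$ acts trivially on $\Pi_{U(2g,0),\vartheta}$. So this space is $D(\Pi)$, which has finite dimension. There is a Weyl element which centralizes $G_0$, inverts $GL_1$ and exchanges $U(2g,0)$ with $U(0,2g)$. Thus if $|t|^x$ is the absolute value of a character of $GL_1$ in $D(\Pi)$, so is $|t|^{c-x}$. Casselman's criterion requires both $x$ and $c-x$ to be at least $g+\frac12$, which is impossible.
\end{proof}

For a compact open subgroup $U'\subset U$, let $e_{U'}$ be the projector onto the $(U',\vartheta)$-eigenspace.

\begin{lemma}\label{lemuniform}
Given a compact open subgroup $C\subset G$, there is a $U'$ such that $e_{U'}\Pi^C=0$ for every irreducible, tempered, nongeneric $\Pi$.
\end{lemma}

\begin{proof}
By the classification of tempered representations, $\Pi$ is an irreducible induction $\pi_1\times\dots\times\pi_r\rtimes\Pi_0$. Here the $\pi_i$ are discrete series which are not self-dual, and $\Pi_0$ is a summand of a representation induced from self-dual discrete series of general linear groups and a discrete series of an orthogonal group. If $\Pi^C\neq0$, there are finitely many possibilities for all these discrete series up to unramified twist. Hence there are finitely many possibilities for $\Pi_0$, and $\Pi_0$ is not generic.

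So $\Pi$ lies in one of finitely many families $\Pi_\lambda=\pi_1\lambda_1\times\dots\times\pi_r\lambda_r\rtimes\Pi_0$, where $\lambda$ runs over a compact torus of unramified characters. Each $\Pi_\lambda$ is tempered without generic constituents, so $D(\Pi_\lambda)=0$. Exhaust $U$ by compact open subgroups $U_1\subset U_2\subset\cdots$. The Zariski closed sets $\{\lambda: e_{U_i}\Pi_\lambda^C=0\}$ cover the torus. By Baire's theorem one of them is the whole torus.
\end{proof}

\subsection{A nontempered automorphic representation}\label{subcap}

Fix a good $\rho$, attached to $\pi$, and let $\phi_v$ be the Langlands parameter of $\pi_v$. Let $G$ now be the form of $SO_{2g+3}$ over $F$ which is compact at infinity and split at all finite places other than $v_0$. Let $G^*$ be the split form and $H=SO_{2g+1}\times SO_3$.

We mostly consider Arthur parameters $\psi=\pi'\boxplus\sigma$. Here $\pi'$ is cuspidal of symplectic type on $GL_{2g}$, and $\sigma$ is either cuspidal on $PGL_2$ or is the parameter $[2]$ of the trivial representation. Let $s$ be the element of the centralizer which is $1$ on $\pi'$ and $-1$ on $\sigma$. The parameter $\psi_v$ defines stable characters of $G^*(F_v)$ and of $H(F_v)$. Let $\Theta_v(\psi)$ and $\Theta^H_v(\psi)$ be their transfers to $G(F_v)$. We need the following facts.

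\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The automorphic spectrum of $G$ is the sum of spaces $L^2_\psi$ indexed by discrete parameters. At infinity, a constituent of $L^2_\psi$ has the infinitesimal character of $\psi$, and at finite $v\ne v_0$ it lies in the packet of $\psi_v$. For $\psi=\pi'\boxplus\sigma$ the character of $L^2_\psi$ is
\begin{equation}\label{eqtrace}
\tfrac12\Big(\epsilon_\psi\prod_v\Theta_v(\psi)+\prod_v\Theta^H_v(\psi)\Big),
\end{equation}
where $\epsilon_\psi=1$ if $\sigma$ is cuspidal and $\epsilon_\psi=\epsilon(1/2,\pi')$ if $\sigma=[2]$.

This is the stabilized trace formula for $G$ combined with the stable multiplicity formula \cite[Theorem 4.1.2]{Art}; see \cite[\S4]{Tai} and \cite{Ish}. Only discrete parameters occur because the infinitesimal character is regular. The two coefficients $\frac12$ are $|\mathcal S_\psi|^{-1}$ and $\iota(G,H)$. In this form the statement needs no nontempered packets at $v_0$.

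\item\label{A2} If $\psi_v$ is tempered, then $\Theta_v=e_v\sum\Pi$ and $\Theta_v^H=e_v\sum\langle s,\Pi\rangle\Pi$, summed over the $L$-packet, where $e_v$ is the Kottwitz sign \cite{Art,MoR,Ish}. For finite $v$ the packet is indexed by the characters of the component group with a prescribed value on the center. If $G$ is split at a finite $v$, a generic or unramified member has trivial character \cite{Art,Ato}.

\item\label{A3} Let $v\ne v_0$ be finite. A packet has an unramified member only if $\psi_v$ is unramified. If a character $\mu$ of $GL_1$ occurs in the normalized Jacquet module along $P$ of a member, then $\mu^{\pm1}$ occur in the semisimple representation of the Weil group attached to $\psi_v$ \cite{Mo09}.

Let $J_v$ be the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi_v^{\mathrm{gen}}$, where $\pi_v^{\mathrm{gen}}$ is the generic representation of $SO_{2g+1}(F_v)$ with parameter $\phi_v$. Then $J_v$ has coefficient $1$ in both $\Theta_v$ and $\Theta_v^H$ for $\phi_v\oplus[2]$, by \cite[Proposition 7.4.1]{Art} and \cite{Mo11}.

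\item\label{A4} Let $v$ be real or one of $v_0,v_1$. Let $\St$ be the parameter of the Steinberg representation of $PGL_2(F_v)$, meaning the discrete series of weight two if $v$ is real. The parameter $\phi_v\oplus\St$ is that of a discrete series, by (2) and (3) of Definition \ref{defgood}. On both $G^*$ and $H$, the stable characters of $\phi_v\oplus[2]$ and $\phi_v\oplus\St$ add up to a character induced from a proper parabolic subgroup.

On $H$ this is the familiar identity for $PGL_2$. On $G^*(\mathbb R)$ it is the two-term character formula of Adams--Johnson \cite{AJ}, which applies by \cite{AMR}. At finite $v$ it follows from the compatibility of stable characters with the Aubert involution \cite[Appendix A]{Xu}, because the packet of $\phi_v\oplus\St$ has no nonzero proper Jacquet module except along $P$.

Finally, for finite $v$, the members of the packet of $\phi_v\oplus\St$ on $G(F_v)$ with $\langle s,\Pi\rangle=-1$ are supercuspidal, by M\oe glin's criterion \cite{Mo11,MoR}.
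\end{enumerate}

\begin{proposition}\label{propcap}
\begin{enumerate}[label=(\alph*)]
\item If $\Pi\subset L^2_{\pi'\boxplus\sigma}$ with $\sigma$ cuspidal, then each $\Pi_v$ lies in the tempered packet of $\pi'_v\oplus\sigma_v$, and $\prod_v\langle s,\Pi_v\rangle=1$.
\item Assume $\epsilon(\rho)=-1$. There are a set $Z$ with $v_0\in Z\subset\{v_0,v_1\}$ and a representation $\Pi^0\subset L^2_{\pi\boxplus[2]}$ as follows. For finite $v\notin Z$ we have $\Pi_v^0=J_v$. For $v\in Z\cup\{v\mid\infty\}$, the component $\Pi_v^0$ lies in the packet of $\phi_v\oplus\St$, and is supercuspidal if $v\in Z$. With the signs of these tempered packets,
\[\prod_{v\in Z\cup\{v\mid\infty\}}\langle s,\Pi^0_v\rangle=-1.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is \eqref{eqtrace} with \ref{A2}. For (b), at real places take the only member of the packet. At $v_0$ take a member with $\langle s,\cdot\rangle=-1$. One exists for either form of $G$, since $s$ is not central. If the product of these signs is $-1$, put $Z=\{v_0\}$. Otherwise put $Z=\{v_0,v_1\}$ and make the same choice at $v_1$.

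Transfer commutes with parabolic induction. So by \ref{A4}, at each of these places the coefficients of $\Pi_v^0$ in $\Theta_v$ and $\Theta_v^H$ for $\phi_v\oplus[2]$ are $-e_v$ and $-e_v\langle s,\Pi_v^0\rangle$. By \ref{A3} and \eqref{eqtrace}, the multiplicity of $\Pi^0$ is $\pm\frac12(\epsilon(\rho)-1)\ne0$.
\end{proof}

\section{The Eisenstein congruence}\label{seceis}

We prove Theorem \ref{thmC} by contradiction. Throughout this section $\rho$ is good, $\epsilon(\rho)=-1$, and
\begin{equation}\tag{$*$}\label{eqvanish}
H^1_f(F,\rho)=H^1_f(F,\rho(-1))=0.
\end{equation}
Section \ref{subhecke} introduces a Hecke algebra at an auxiliary level. Section \ref{subred} shows that, up to a bounded error, it sees only endoscopic forms. Section \ref{subcong} derives the contradiction. We may enlarge $\cO$ once at the outset.

\subsection{The Hecke algebra}\label{subhecke}

Take $\Pi^0$ and $Z$ from Proposition \ref{propcap}. Let $S_0$ be the set of finite places outside $Z$ where $\pi$ is ramified, and let $S=S_0\cup Z\cup\{v\mid p\}$. Let $\mathcal A$ be the module of smooth algebraic modular forms on $G$ of hyperspecial level at $p$, with values in an $\cO$-lattice in the algebraic representation determined by $\Pi^0_\infty$.

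Since $J_v$ embeds in $|\cdot|^{-1/2}\rtimes\pi_v^{\mathrm{gen}}$, we have $D(J_v)\ne0$. Choose a pure tensor $f\in\mathcal A$ in $\Pi^0$, spherical outside $S_0\cup Z$, with nonzero image in $D(J_v)$ for $v\in S_0$. Let $C=\prod C_v$ fix $f$, with $C_v$ hyperspecial outside $S_0\cup Z$ and $C_{v_0}$ torsion-free.

Define an operator $\mathsf h=\prod_{v\in S_0\cup Z}\mathsf h_v$ as follows. For $v\in S_0$ take $\mathsf h_v=e_{U'}$ from Lemma \ref{lemuniform}. It is integral because $v\nmid p$. For $v\in Z$ take an integral multiple of the idempotent in the Hecke algebra of $C_v$ which isolates the supercuspidal representation $\Pi_v^0$. Then $\mathsf hf\ne0$.

Now let $r$ be a large integer. From here on, \emph{bounded} means bounded independently of $r$. Choose a place $w\notin S$ with $\rho(\Fr_w)\equiv\rho(\gamma_0)\pmod{p^r}$. Its norm $q$ is $1$ modulo $p^r$. Let $\Delta$ be the quotient of order $p^r$ of the multiplicative group of its residue field. Let $C_0\subset C$ be the stabilizer of an isotropic line modulo $w$, and $C_1$ the kernel of the resulting map $C_0\to\Delta$. Since $C$ acts with trivial stabilizers on $G(F)\backslash G(\A_{F,f})$, the module $\mathcal A^{C_1}$ is free over $\cO[\Delta]$.

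Each Arthur parameter $y$ contributing to $\mathcal A^{C_1}$ has a semisimple Galois representation $r_y\cong r_y^\vee(1)$ of dimension $2g+2$, built from those of its cuspidal constituents. By \ref{A1} and \ref{A3}, it is unramified outside $S\cup\{w\}$ and crystalline above $p$, with weights independent of $y$ and $r$. For $x=\pi\boxplus[2]$ we have $r_x=\rho\oplus1\oplus\chi$.

The functions $y\mapsto\tr r_y(\Fr_v)$ are eigenvalues of integral Hecke operators. They generate a finite $\cO$-algebra. Let $\TT$ be its local factor containing $x$, and let $\fp$ be the kernel of $x:\TT\to\cO$. For the parameters $y$ of $\TT$, the semisimplified reduction of $r_y$ is $\bar\rho\oplus1\oplus\omega$.

\subsection{Extensions and reducibility}\label{subred}

Let $R$ be the $\TT$-algebra generated by $G_F$ in $\prod_y\mathrm{End}(r_y)$. The representation $r_x$ gives a surjection
\[R\to R_x=M_{2g}(\cO)\times\cO\times\cO,\]
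whose kernel $\fJ$ lies in the radical. Lifting matrix units gives a section $R_x\to R$. Let $e,e_1,e_\chi\in R$ be the images of the three central idempotents. The residual constituents have multiplicity one, so a primitive idempotent has rank one in each $r_y$. Therefore, as in \cite[\S1.4]{BC},
\[eRe=M_{2g}(\TT),\qquad e_1Re_1=e_\chi Re_\chi=\TT.\]
The diagonal blocks of $\fJ$ thus lie in $\fp R$. A product of three blocks of $\fJ$ visits some index twice, so $\fJ^3\subset\fp R$.

\begin{lemma}\label{lemribet}
There is $t_1\in\TT$, with $x(t_1)$ nonzero of bounded valuation, which annihilates $B=eR(1-e)$.
\end{lemma}

\begin{proof}
The section splits $R/\fJ^2=R_x\oplus\fJ/\fJ^2$, and the second projection is a derivation. Let $M=\Hom(M',M'')$, where $M',M''$ are two different lattices among $\rho,1,\chi$. A map of $R_x$-bimodules $\varphi:\fJ/\fJ^2\to M/\varpi^m$ then gives a class
\[c_\varphi\in H^1(G_{F,S\cup\{w\}},M/\varpi^m).\]
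The map $\varphi\mapsto c_\varphi$ is injective. Indeed, the derivation defined by $\varphi$ kills the central subalgebra $\TT$. So if it is inner on $G_F$ it is inner on $R$, and then it vanishes on $\fJ$. The extension defined by $c_\varphi$ is a finite $R$-module. It is therefore a subquotient of a sum of the $r_y$, and so of a crystalline representation with weights in a fixed interval.

First take $m=1$. The dimensions of these cohomology groups are bounded, since $S$ is fixed and only one place is added. So the off-diagonal blocks of $\fJ/\fJ^2$ have boundedly many generators. As $\fJ^3\subset\fp R$, the $\TT$-modules $R$ and $B$ have boundedly many generators.

Next let $M$ be $\rho$ or $\rho(-1)$. We claim that the classes $c_\varphi$ have bounded order. The element $\det(\Fr_w-q\mid M)$ is congruent to $\det(\rho(\gamma_0)-1)$ modulo $p^r$, so it has bounded valuation. Multiplication by it makes $c_\varphi$ unramified at $w$.

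Let $X_m\subset H^1(G_{F,S},M/\varpi^m)$ be the finite set of classes which are nonzero modulo $\varpi$ and whose extensions are, above $p$, subquotients of crystalline representations with weights in our interval. If the claim failed, these sets would all be nonempty, because $H^0(F,M/\varpi)=0$. An element of $\varprojlim X_m$ is a nontorsion class in $H^1(G_{F,S},M)$, which is crystalline by Liu's theorem. This contradicts \eqref{eqvanish} and proves the claim.

So for a bounded $c$ we have $\varpi^cB\subset e\fJ^2(1-e)\subset\fp B+B\fJ'$, where $\fJ'=(1-e)\fJ(1-e)$. Since $\fJ'^2\subset\fp R$, it follows that $\varpi^{2c}B\subset\fp B$. If $B$ has $b$ generators, the determinant trick gives $t_1\equiv\varpi^{2cb}\pmod\fp$ with $t_1B=0$.
\end{proof}

Put $\rho_\TT(\gamma)=e\gamma e\in M_{2g}(\TT)$, and let $\rho_y$ be its specialization at $y$. If $y(t_1)\ne0$, the image of $1-e$ in $r_y$ is Galois stable. By semisimplicity $r_y=\rho_y\oplus\sigma_y$, where $\rho_y$ is a lift of $\bar\rho$ and $\dim\sigma_y=2$.

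\begin{lemma}\label{lemendo}
There is $t\in\TT$, with $x(t)$ nonzero of bounded valuation, such that each $y$ with $y(t)\ne0$ has the form $\pi'\boxplus\sigma$ of Section \ref{subcap}. Moreover $\pi'$ corresponds to $\rho_y$, which has the Hodge--Tate weights of $\rho$ and has the inertial type of $\rho$ at the places of $Z$.
\end{lemma}

\begin{proof}
Let $\TT'$ be the quotient of $\TT$ acting faithfully on the $y$ with $y(t_1)\ne0$. Over $\TT'$ the map $\rho_\TT$ is a representation. For $v\in Z$ let $R_v$ be the $GL_{2g}$-lifting ring of $\bar\rho|_{G_v}$. For $v\mid p$ let $R_v$ be the crystalline lifting ring with weights in our interval \cite{Kis}. We get maps $R_v\to\TT'$.

The point $\rho|_{G_v}$ is smooth on the generic fiber of $R_v$, by purity or by \cite{Kis}. We may assume all components are geometrically irreducible. Choose, independently of $r$, an element of $R_v$ which is nonzero at this point and vanishes on the components not containing it. Let $t$ be the product of $t_1$ with lifts to $\TT$ of the images of these elements.

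If $y(t)\ne0$, then $\rho_y$ lies on the same local components as $\rho$. This gives the assertions on weights and inertial types, and shows that $\rho_y$ is potentially diagonalizable. As $2g>2$, the self-duality of $r_y$ gives $\rho_y\cong\rho_y^\vee(1)$. The pairing is alternating because it is so modulo $\varpi$. By Theorem \ref{thmblggt}(a), $\rho_y$ is automorphic. By Lemma \ref{lemsummand}, $y$ is not a single cuspidal representation.

Since $\rho_y$ is irreducible, $y$ must be the sum of a cuspidal $\pi'$ on $GL_{2g}$ and a two-dimensional parameter. The latter is cuspidal or is $\eta[2]$ with $\eta^2=1$. In the second case $\{\bar\eta,\bar\eta\omega\}=\{1,\omega\}$, so $\eta=1$.
\end{proof}

\subsection{The congruence}\label{subcong}

Let $\varpi_w$ be a uniformizer at $w$, and let $a\in G(F_w)$ be the element $\varpi_w$ of the factor $GL_1$ of the Levi of $P$. Take $\Fr_w$ to correspond to $\varpi_w^{-1}$. Let $b$ now be the order of the Weyl group of $G$, and put
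\[u=q^{-g}[C_1aC_1],\qquad Q(X)=\big(X\det(X-\rho_\TT(\Fr_w))\big)^b\in\TT[X],\qquad \mathbf t=\mathsf h\,t\,Q(u).\]
The operator $\mathbf t:\mathcal A^{C_1}\to\mathcal A$ commutes with $\Delta$.

\begin{lemma}\label{lemkill}
The group $\Delta$ acts trivially on the image of $\mathbf t$.
\end{lemma}

\begin{proof}
Otherwise there are an automorphic representation $\Pi$ and a character $\theta\ne1$ of $\Delta$ such that $\mathbf t$ is nonzero on the $\theta$-part of $\Pi^{C_1}$. Its parameter $y$ has $y(t)\ne0$, so $y=\pi'\boxplus\sigma$ as in Lemma \ref{lemendo}.

The representation $\Pi_w$ embeds in a tamely ramified principal series, so its $C_1$-invariants have dimension at most $b$. Hence $u$ has an eigenvalue on the $\theta$-part which is neither zero nor an eigenvalue of $\rho_y(\Fr_w)$. By Jacquet's lemma this eigenvalue is $q^{1/2}\mu(\varpi_w)$, for a character $\mu$ in the normalized Jacquet module whose restriction to the units is $\theta$. By \ref{A3}, the character $\mu^{-1}|\cdot|^{1/2}$ is a constituent of $r_y|_{G_w}$. Its value on $\Fr_w$ is our eigenvalue, so it is a constituent of $\sigma_y$.

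Thus $\sigma\ne[2]$, and $\sigma_w=\mu\oplus\mu^{-1}$. So $s$ lies in the connected centralizer at $w$, and $\langle s,\Pi_w\rangle=1$.

Now $\Pi$ is tempered. At $v\in S_0$ it is generic, by the choice of $\mathsf h_v$. So $\langle s,\Pi_v\rangle=1$ at all finite places outside $Z$. At $v\in Z$ and at real places we have $\Pi_v=\Pi^0_v$, with parameter $\phi_v\oplus\St$. The last assertion of Lemma \ref{lemendo} forces $\sigma_v=\St$ at these places. Therefore $\prod_v\langle s,\Pi_v\rangle=-1$ by Proposition \ref{propcap}(b). This contradicts Proposition \ref{propcap}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By freeness, $f=\sum_{d\in\Delta}df'$ for some $f'\in\mathcal A^{C_1}$. Lemma \ref{lemkill} gives $\mathbf tf=p^r\,\mathbf tf'$.

Let $\mathrm{Tr}$ be the trace from $C_0$ to $C$ at $w$. Counting cosets gives $\mathrm{Tr}(u^if)=q^{2g+1-gi}[Ca^iC]f$ for $i\ge1$. By Macdonald's formula, the Satake transform of $[Ca^iC]$ becomes a Weyl orbit sum at $q=1$. So $\mathrm{Tr}(u^if)$ is $f$ times a scalar congruent to $\tr r_x(\Fr_w^i)$ modulo $q-1$.

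Write $Q_x$ for the specialization of $Q$ at $x$. It vanishes on $\rho(\Fr_w)$. Hence $\mathrm{Tr}(Q(u)f)$ is $f$ times a scalar congruent to
\[Q_x(1)+Q_x(q)\equiv2\det(1-\rho(\gamma_0))^b\pmod{p^r}.\]
We conclude that
\[2\,x(t)\det(1-\rho(\gamma_0))^b\cdot\mathsf hf\in p^r\mathcal A .\]
The scalar has bounded valuation and $\mathsf hf$ is a fixed nonzero form. This is impossible for large $r$.
\end{proof}

\section{Raising the level}\label{seclevel}

In this section $\rho$ is good and its image $\mathcal G$ contains an open subgroup of $Sp_{2g}(\cO)$. We approximate $\rho$ by good representations satisfying \eqref{eqvanish}. Section \ref{subultra} sets up cohomology for sequences of auxiliary primes, Section \ref{subselmer} chooses the primes, and Section \ref{subhensel} constructs the approximations.

Let $S$ be the set of places which divide $p$ or are ramified for $\rho$. Let $T$ be the lattice of $\rho$, and let $\fg=\mathfrak{sp}(T)$.

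\subsection{Sequences of primes}\label{subultra}

We use the language of ultraprimes from \cite{Swe}. Fix a nonprincipal ultrafilter on the integers $j\ge1$. Limits, ultraproducts and the phrase ``for most $j$'' refer to it. An \emph{ultraprime} is a sequence $\bq=(q_j)$ of places outside $S$, with chosen Frobenius elements $\Fr_j$. Put $\gamma_\bq=\lim\rho(\Fr_j)\in\mathcal G$. For a finite set $\mathbf Q$ of ultraprimes whose $j$th terms are distinct, let $\Sigma_j$ be the union of $S$ and these terms.

Let $M$ be a Tate twist of $T$ or $\fg$, and $M_E=M\otimes E$. The groups $H^i(G_{F,\Sigma_j},M/\varpi^m)$ have order bounded in $j$, so their ultraproduct is finite. Let $H^i(\mathbf Q,M)$ be the inverse limit over $m$ of these ultraproducts, tensored with $E$. Define the local groups $H^i(\bq,M)$ in the same way. These operations are exact on systems of finite groups of bounded order. So local duality, the Poitou--Tate sequence and the Euler characteristic formulas hold for these finite-dimensional spaces.

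We only use ultraprimes for which $\gamma=\gamma_\bq$ is diagonalizable with multiplier $\nu\ne1$. Write $M^\lambda$ for the $\lambda$-eigenspace of $\gamma$ on $M_E$. Evaluating cocycles on Frobenius and on a generator of tame inertia gives
\[H^1(\bq,M)=M^1\oplus M^\nu .\]
The first summand is the unramified part. The second is dual to the unramified part for $M^\vee(1)$.

\begin{lemma}\label{lemcheb}
Let $z\in H^1(\mathbf Q,M)$ and $z'\in H^1(\mathbf Q,M^\vee(1))$ be nonzero, and let $\gamma\in\mathcal G$. Let $\lambda,\lambda'$ be nonzero $\gamma$-invariant linear forms on $M_E$ and $M_E^\vee(1)$. There is a new ultraprime $\bq$ with $\gamma_\bq=\gamma$ at which $\lambda(z(\Fr))$ and $\lambda'(z'(\Fr))$ are both nonzero.
\end{lemma}

\begin{proof}
After scaling, represent $z$ by cocycles $z_j$ with values in $M/\varpi^{m_j}$, where $m_j\to\infty$. Their limit is a cocycle on $\Gamma=\prod_jG_F$, which acts through the map $\lim\rho:\Gamma\to\mathcal G$. Let $\Gamma_0$ be the kernel of this map.

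If $z$ vanished on $\Gamma_0$, it would come from a cocycle on $\mathcal G$. That cocycle is continuous, since subgroups of finite index in $\mathcal G$ are open. But $H^1(\mathcal G,M_E)=0$ by Lazard's comparison and Whitehead's lemma. So $z(\Gamma_0)$ is a nonzero $\mathcal G$-stable group, and it spans the irreducible representation $M_E$. The same holds for $z'$.

Thus $\lambda z$ and $\lambda'z'$ are nonzero homomorphisms $\Gamma_0\to E$. On the fiber of $\Gamma$ over $\gamma$, each vanishes at most on a coset of a subgroup of infinite index. So both are nonzero at some $(\sigma_j)$ in this fiber. By Chebotarev's theorem choose $q_j\notin\Sigma_j$ such that $\Fr_j$ and $\sigma_j$ have the same image under $z_j$, $z'_j$ and $\rho\bmod\varpi^j$.
\end{proof}

\subsection{Killing three Selmer groups}\label{subselmer}

We use elements $\gamma\in\mathcal G$ which are diagonal in a symplectic basis of $T$, with multiplier $\nu\in1+p\Z_p$ different from $1$. They are of three types, according to their eigenvalues on a distinguished symplectic block:
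\[\text{(a) } \nu,\,1;\qquad\text{(b) }\nu^2,\,\nu,\,1,\,\nu^{-1};\qquad\text{(c) }-\nu,\,-1.\]
The other eigenvalues come in pairs $x_i,\nu/x_i$, and we require $\nu$ and the $x_i$ to be multiplicatively independent.

Types (a) and (b) exist near the identity, because $\mathcal G$ is open in the group of similitudes with multiplier in $\Z_p^\times$, and $g\ge2$. For (c), note that $\bar\rho(G_{F(\zeta_p)})$ has a nontrivial self-dual absolutely irreducible representation, so it has even order. Hence $\mathcal G$ contains an involution with multiplier $1$. Multiply it by a suitable diagonal element near the identity.

Each such $\gamma$ is regular. So $\fg^1$ is a Cartan subalgebra $\mathfrak t$, and $\fg^\nu$ is the sum of the root spaces for $I=\{\alpha:\alpha(\gamma)=\nu\}$. The set $I$ consists of the simple roots of the distinguished block.

For $M\in\{T(-1),T,\fg\}$ define $\Sel(\mathbf Q,M)\subset H^1(\mathbf Q,M)$ by the Bloch--Kato conditions at $S$ and the following conditions at each $\bq\in\mathbf Q$:
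\begin{itemize}
\item for $\fg$, the subspace $\big(\bigcap_{\alpha\in I}\ker\alpha\big)\oplus\fg^\nu$;
\item for $T$ in types (a) and (b), and for $T(-1)$ in type (b), the line $M^\nu$;
\item in the remaining cases, where $M^\nu=0$, the whole local group.
\end{itemize}

\begin{proposition}\label{propselmer}
There is a set $\mathbf Q$ of ultraprimes of these types for which $\Sel(\mathbf Q,M)=0$ for $M=T(-1),T,\fg$.
\end{proposition}

\begin{proof}
At each $\bq$ the local condition has dimension $\dim M^1$. At each embedding of $F$, the number of positive Hodge--Tate weights of $M$ equals the dimension of the invariants of complex conjugation. This number is $g^2$ for $\fg$. It is $g$ for $T$ and for $T(-1)$, because $1$ is not a weight of $T$. By the Greenberg--Wiles formula, $\Sel(\mathbf Q,M)$ has the same dimension as its dual Selmer group, for every $\mathbf Q$.

We treat $T(-1)$ with ultraprimes of type (b), then $T$ with type (a), then $\fg$ with type (c). Later ultraprimes impose the unramified condition on the earlier modules, so they do not change the earlier Selmer groups.

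In each of the three cases $M^\nu$ is a line, and the local condition is $\ker\lambda\oplus M^\nu$ for a nonzero linear form $\lambda$ on $M^1$. Suppose there is a nonzero $z\in\Sel(\mathbf Q,M)$, and take a nonzero $z'$ in the dual Selmer group. By Lemma \ref{lemcheb}, choose $\bq$ with $\lambda(z(\Fr))\ne0$ and with $z'$ nonzero at $\bq$.

Pair a class in $\Sel(\mathbf Q\cup\{\bq\},M)$ with $z'$. Global reciprocity shows that the class is unramified at $\bq$. So the new Selmer group is contained in the old one, and it does not contain $z$. We conclude by induction on the dimension.
\end{proof}

\subsection{Construction of the lifts}\label{subhensel}

\begin{proposition}\label{proplevel}
There are good representations $\rho'$ over $\cO$, arbitrarily close to $\rho$ and with the same Hodge--Tate weights, such that $H^1_f(F,\rho')=H^1_f(F,\rho'(-1))=0$.
\end{proposition}

\begin{proof}
Take $\mathbf Q$ from Proposition \ref{propselmer}, and write $d=\dim\fg$.

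\emph{Step 1. Local charts.} For $v\in S$, the representation $\rho|_{G_v}$ is a smooth point on the generic fiber of the symplectic lifting ring. Here we take the crystalline ring of the given weights if $v\mid p$; see \cite{BG}. The dimension $d_v$ is $d$ if $v\nmid p$, and $d+g^2[F_v:\Q_p]$ if $v\mid p$. A small polydisc around this point gives a lift over $\cO[[t_1,\dots,t_{d_v}]]$ which equals $\rho|_{G_v}$ at the origin. Its derivative maps $E^{d_v}$ injectively to the cocycles with class in $H^1_f$.

At $q_j$, let $\gamma_j$ be obtained from $\gamma_\bq$ by replacing $\nu$ with the norm of $q_j$. Use the tame lifts which send Frobenius and a generator of tame inertia to
\[\beta\,\gamma_j\,\exp(A)\,\beta^{-1}\qquad\text{and}\qquad \beta\exp\Big(\sum_{\alpha\in I}n_\alpha X_\alpha\Big)\beta^{-1}.\]
Here the $X_\alpha$ are root vectors, $A\in\bigcap_{\alpha\in I}\ker\alpha$ is small, and $\beta$ is a product of one small element from each root group. There are $d$ parameters. At the origin this chart is congruent to $\rho|_{G_{q_j}}$ modulo $\varpi^{m_j}$, with $m_j\to\infty$. The limit of its derivative is injective, because $\gamma_\bq$ is regular. The classes in its image satisfy our local condition at $\bq$.

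\emph{Step 2. Solving the global equations.} By \cite[Proposition 4.1.1]{BG}, the symplectic lifting ring of $\bar\rho$ on $G_{F,\Sigma_j}$ has a presentation over the completed tensor product of the local lifting rings in which the relations outnumber the variables by $(|\Sigma_j|-1)d+g^2[F:\Q]$. A minimal presentation has size bounded in $j$. Pulling back to the charts gives, for most $j$, a ring
\[\cO[[y_1,\dots,y_N]]/(f_{j,1},\dots,f_{j,N-d})\]
with $N$ independent of $j$. The representation $\rho\bmod\varpi^{m_j}$ is a point of this ring, which we move to the origin. Thus $f_{j,i}(0)\to0$. Let $\mathcal J$ be the limit of the Jacobian matrices at the origin.

An integral vector in $\ker\mathcal J$ gives, for each $m$ and most $j$, a first-order deformation of $\rho\bmod\varpi^m$. So it gives a limit cocycle whose class lies in $\Sel(\mathbf Q,\fg)=0$, and this cocycle is a coboundary. The cocycle determines the vector. Indeed, it determines the chart coordinates by Step 1, and our ring is generated by these coordinates and the matrix entries of the universal lift. Hence $\dim\ker\mathcal J\le d$, and $\mathcal J$ has a nonzero maximal minor.

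By Hensel's lemma, for most $j$ the equations have a solution over $\cO$, and these solutions tend to the origin. We obtain symplectic representations $\rho_j\to\rho$ whose local restrictions lie in the charts. They are automorphic by Theorem \ref{thmblggt}(a), and good for most $j$.

\emph{Step 3. The Selmer groups of $\rho_j$.} Let $M$ be $T$ or $T(-1)$, and let $M_j$ be the corresponding lattice for $\rho_j$. Suppose that $H^1_f(F,M_j\otimes E)\ne0$ for most $j$. Choose integral classes $z_j$ in these spaces which are nonzero modulo $\varpi$. Since $H^0(F,M/\varpi)=0$, their limit $z\in H^1(\mathbf Q,M)$ is nonzero. It is crystalline above $p$ by Liu's theorem, and the conditions at the other places of $S$ are empty.

Let $\bq$ be an ultraprime at which the local condition is the line $M^\nu$. The distinguished block is a direct summand $Y_j$ of $M_j|_{G_{q_j}}$. Its Frobenius eigenvalues are consecutive powers of the norm $q$ of $q_j$, including $1$ and $q$. As $\rho_j$ is pure, its monodromy on $Y_j$ is regular nilpotent. So Frobenius does not act by $1$ on the kernel of monodromy, nor by $q$ on the cokernel. Thus $H^0$ and $H^2$ of $Y_j\otimes E$ vanish, and so does $H^1$.

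The $Y_j$-component of $z_j(\Fr_j)$ therefore lies in $(\Fr_j-1)(Y_j\otimes E)$. Its coordinate along the eigenvalue $1$ is zero. In the limit, $z$ satisfies the local condition at $\bq$. So $0\neq z\in\Sel(\mathbf Q,M)$, a contradiction. We may take $\rho'=\rho_j$ for most $j$.
\end{proof}

\begin{corollary}\label{corgood}
If $\rho$ is good and its image contains an open subgroup of $Sp_{2g}(\cO)$, then $\delta(\rho)=1$.
\end{corollary}

\begin{proof}
Take $\rho'$ as in Proposition \ref{proplevel}, close enough for Lemma \ref{lemcont} to apply. Then $\delta(\rho)=\delta(\rho')$ by \eqref{eqdelta}, and $\delta(\rho')=1$ by Theorem \ref{thmC}.
\end{proof}

\section{Artin representations}\label{secartin}

We return to the setting of the introduction. Section \ref{subray} identifies $m(\tau,\xi)$ with the dimension of a self-dual Selmer group, and Section \ref{submain} proves the main theorem. Write $\dim\tau=2n$ and $[K:\Q]=2r_2$.

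\subsection{Half twists and ray class groups}\label{subray}

\begin{lemma}\label{lemhalf}
Let $K$ be totally complex and let $p$ be an odd prime unramified in $L$. A half twist adapted to $L$ exists if and only if $f_v=[K_v:\Q_p]$ is even for every $v\mid p$. This holds for a set of primes of positive density.
\end{lemma}

\begin{proof}
The obstruction to taking a square root of $\chi$ is a class in $H^2(K,\{\pm1\})\subset\mathrm{Br}(K)$. At a finite place it vanishes if and only if $\chi_v(-1)=1$. This value is $1$ for $v\nmid p$ and $(-1)^{f_v}$ for $v\mid p$. A square root can be made adapted, because quadratic characters can be prescribed at finitely many places. Finally, if the Frobenius at $p$ in the Galois closure of $K$ is a complex conjugation, then every $f_v$ is $2$.
\end{proof}

Assume from now on the hypotheses of Theorem \ref{thmA}. Realize $V=\tau\otimes\xi$ on a self-dual $\cO$-lattice. It is symplectic, and pure at all $v\nmid p$. Inertia at such $v$ acts through a finite group of order prime to $p$, so $\cL(V_v)$ is the unramified condition.

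At $v\mid p$ the representation $\tau$ is unramified. Write $\tau|_{G_v}=\bigoplus_{i=1}^n(\alpha_{v,i}\oplus\alpha_{v,i}^{-1})$ as an orthogonal sum of hyperbolic planes. We consider two systems of local conditions on $\overline V$, both unramified away from $p$. At $v\mid p$, put
\[\mathcal F_v=\bigoplus_iH^1(G_v,\bar\alpha_{v,i}\bar\xi).\]
Let $\mathcal W_v$ consist of the classes whose restriction to $L_\xi$ has conductor dividing $\fP^2$, where $\fP$ is a prime above $v$. Since $[L_\xi:K]$ is prime to $p$, class field theory gives
\[\Sel_{\mathcal W}=\Hom_{\Gal(L_\xi/K)}(\Cl_{\mathfrak m}(L_\xi),\overline V),\qquad\dim\Sel_{\mathcal W}=m(\tau,\xi).\]

\begin{lemma}\label{lemray}
Both $\mathcal F_v$ and $\mathcal W_v$ are Lagrangian, and
\[m(\tau,\xi)\equiv\dim\Sel_{\mathcal F}+nr_2\pmod2.\]
\end{lemma}

\begin{proof}
The character $\bar\xi$ has order $2(p-1)$ on inertia. So each of the $2n$ characters $\beta=\bar\alpha_{v,i}^{\pm1}\bar\xi$ has $H^0=H^2=0$ and $\dim H^1(G_v,\beta)=f_v$. Hence $\mathcal F_v$ is Lagrangian.

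Let $U^i$ be the higher unit groups of the completion of $L_\xi$ at $\fP$. Its absolute ramification index is $2(p-1)$. The classes in $H^1(G_v,\beta)$ of conductor dividing $\fP^2$ are the equivariant homomorphisms from $U^1/U^2=\fP/\fP^2$ to $\beta$. Inertia acts on $\fP/\fP^2$ by a character $\kappa$ with values in $\mathbb F_{p^2}^\times$, and $\kappa^2=\omega$.

Thus $\fP/\fP^2\otimes k$ is the sum, over the $f_v$ embeddings $\iota$ of the residue field of $K_v$ into $k$, of the representations induced from inertia by $\iota\kappa$. The two square roots of $\omega$ on the cyclic inertia group are $\iota\kappa$ and $\iota\kappa^p$. Each arises from half of the embeddings. So the classes in question form a space of dimension $f_v/2$ for each $\beta$. It follows that $\dim\mathcal W_v=nf_v$ and $\dim(\mathcal W_v\cap\mathcal F_v)=nf_v/2$.

Under the Hilbert symbol of order $p$, the orthogonal complement of $U^2$ is generated by $U^{2p-1}$ and $p$th powers. A character of order $p$ which is trivial on $U^2$ is therefore the Kummer character of an element of $U^{2p-1}\subset U^2$. Two such characters have trivial cup product. So $\mathcal W_v$ is isotropic, hence Lagrangian. The congruence follows from Proposition \ref{propparity}(b), as $\sum_{v\mid p}nf_v/2=nr_2$.
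\end{proof}

\subsection{The parity at $s=1/2$}\label{submain}

\begin{theorem}\label{thmmain}
Under the hypotheses of Theorem \ref{thmA}, we have $(-1)^{m(\tau,\xi)}=W(\tau)$.
\end{theorem}

\begin{proof}
Let $\bar\rho=\Ind_K^\Q\overline V$. It is symplectic of dimension $2g$, where $g=n[K:\Q]\ge2$. We assume $p$ is large in terms of $g$, as in Section \ref{sublift}.

\emph{Step 1. Irreducibility.} The space of $\bar\rho$ is a sum of $[K:\Q]$ blocks conjugate to $\overline V$. Since $p$ is unramified in $L$, the group $G_{\Q(\zeta_p)}$ permutes the blocks transitively, and each block is absolutely irreducible under its stabilizer. As $\xi$ is adapted, some element of inertia at $\ell$ acts by $-1$ on one block and by $1$ on the others. So the projectors onto the blocks lie in the algebra generated by $G_{\Q(\zeta_p)}$, and $\bar\rho|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible.

\emph{Step 2. A lift at $p$.} Lift each $\bar\alpha_{v,i}\bar\xi$ to a crystalline character $\beta_{v,i}$ of $G_v$. The weights may be changed by multiples of $p^{f_v}-1$, so we can make them all distinct and at least $2$. Put
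\[\rho_p=\bigoplus_{v,i}\Ind_{K_v}^{\Q_p}(\beta_{v,i}\oplus\beta_{v,i}^{-1}\chi).\]
This lift is symplectic, crystalline and potentially diagonalizable, with distinct weights different from $0$ and $1$. We have $H^1_f=H^1$ for $\beta_{v,i}$ and $H^1_f=0$ for $\beta_{v,i}^{-1}\chi$. So Shapiro's lemma identifies $\cL(\rho_p)$ with $\bigoplus_v\mathcal F_v$. The value of a crystalline character at $-1$ is $-1$ raised to the sum of its weights. Therefore
\begin{equation}\label{eqh}
(-1)^{h(\rho_p)}=\prod_{v\mid p}\xi_v(-1)^n .
\end{equation}

\emph{Step 3. A global lift with $\delta=1$.} Apply Theorem \ref{thmfkp} with $\rho_p$ at $p$ and with $\Ind_K^\Q V$ at the other ramified primes. By Theorem \ref{thmblggt}(b), the resulting lift is automorphic over a totally real Galois field $F'$, linearly disjoint from the field cut out by $\bar\rho$. The latter field contains $\zeta_p$.

Choose two unramified primes $q$ whose Frobenius in the compositum of these two fields is a complex conjugation. They split completely in $F'$ and are $-1$ modulo $p$. At each of them $\bar\rho$ is an orthogonal sum of $g$ copies of $1\oplus\omega$. Choose characters $\theta_1,\dots,\theta_g$ of order $p$ of $\Q_{q^2}^\times/\Q_q^\times$ such that the $\theta_i^{\pm1}$ are all distinct. Twist each $\Ind\theta_i$ by the unramified character congruent to $1$ which makes its determinant $\chi$. The sum is a discrete lift of $\bar\rho|_{G_q}$.

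Apply Theorem \ref{thmfkp} again, adding these two local lifts. We obtain a lift $\rho$ which is discrete at both primes and which, by Lemma \ref{lemcont}, satisfies $\cL(\rho|_{G_p})=\cL(\rho_p)$. By Theorem \ref{thmblggt}, it is automorphic over $F'$, and over every subfield $F$ with $F'/F$ solvable. Over such $F$ it is good and has large image. So $\delta(\rho|_{G_F})=1$ by Corollary \ref{corgood}.

By Solomon's theorem, the trivial character of $\Gal(F'/\Q)$ is an integral combination $\sum a_F\Ind_F^\Q1$ over such fields $F$. Dimensions of Selmer groups are additive and invariant under induction. The same holds multiplicatively for the product of the local root numbers at all finite places, because the $F$ are totally real. Also $h(\rho|_{G_F})=[F:\Q]h(\rho)$. Hence
\[\delta(\rho)=\prod_F\delta(\rho|_{G_F})^{a_F}=1.\]

\emph{Step 4. The signs.} The representation $\rho$ is pure away from $p$, being potentially automorphic. Apply \eqref{eqdelta} with the local lifts given by $\Ind_K^\Q V$. By Shapiro's lemma and Step 3,
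\begin{equation}\label{eqfinal}
(-1)^{\dim\Sel_{\mathcal F}}=(-1)^{h(\rho_p)}\prod_{q\ne p}\epsilon\big((\Ind_K^\Q V)_q\big).
\end{equation}
Let $d_K$ be the determinant of $\Ind_K^\Q1$. By inductivity in degree zero, the factor at $q$ is $d_{K,q}(-1)^n\prod_{v\mid q}\epsilon(V_v)$. As $d_K$ is unramified at $p$, the product of the $d_{K,q}(-1)$ is $d_{K,\infty}(-1)=(-1)^{r_2}$.

Next, $\epsilon(V_v)=\epsilon(1/2,\tau_v\otimes\eta_v)$. If $v$ ramifies in $L/K$, then $\eta_v=1$. Otherwise $\tau_v$ is unramified, so $W(\tau_v)=1$ and $\epsilon(V_v)=\eta_v(-1)^n$. In both cases
\[\epsilon(V_v)=W(\tau_v)\,\xi_v(-1)^n.\]
Also $W(\tau_v)=1$ at the places above $p$ and at the complex places. Substitute these values and \eqref{eqh} into \eqref{eqfinal}. The product of the $\xi_v(-1)$ over all finite places is $1$ by reciprocity, so
\[(-1)^{\dim\Sel_{\mathcal F}}=(-1)^{nr_2}W(\tau).\]
Lemma \ref{lemray} now gives $(-1)^{m(\tau,\xi)}=W(\tau)$.
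\end{proof}

\end{document}
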